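\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage{bm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}_{K}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\one}{\mathbf{1}}

\title{An elimination approach to hypergraphs of girth five and $k$-fold Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
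\maketitle

\begin{abstract}
The Tur\'an problem for Berge cycles asks how many edges an $n$-vertex $r$-uniform hypergraph of given girth can have. For girth five the upper bound is $O(n^{3/2})$, and the exponent $3/2$ was known to be correct for $r\le 6$. In this paper we show that the maximum is $n^{3/2-o(1)}$ for every $r$, which proves a conjecture of Verstra\"ete for this girth. We also construct $k$-fold Sidon sets of size $N^{1/2-o(1)}$ for every $k$, which gives the exponent conjectured by Lazebnik and Verstra\"ete. More generally, the nontrivial solutions of any finite family of invariant equations in $s$ variables are avoided by a subset of $\{1,\dots,N\}$ of size $N^{1/(s-2)-o(1)}$. For girth six we obtain $n^{23/17-o(1)}$ edges in every uniformity, improving the exponent $4/3$ that comes from coding theory. The main idea is to reduce the unwanted solutions, by elimination, to finitely many patterns with algebraic coordinates. None of these patterns lies on a circle, so all of them are avoided by a Behrend set built over a number field.
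\end{abstract}

\section{Introduction}
For $\ell\ge2$, a \emph{Berge cycle of length $\ell$} in a hypergraph consists of distinct vertices $v_{1},\dots,v_{\ell}$ and distinct edges $e_{1},\dots,e_{\ell}$ with $v_{j},v_{j+1}\in e_{j}$, where indices are taken modulo $\ell$. The \emph{girth} is the length of a shortest Berge cycle, and a hypergraph is \emph{linear} if its girth is at least three. Let $\ex_{r}(n,\mathcal{C}_{\le\ell})$ be the largest number of edges in an $n$-vertex $r$-uniform hypergraph of girth greater than $\ell$. Choosing one pair inside each edge and applying the theorem of Bondy and Simonovits~\cite{BS} gives
\begin{align*}
\ex_{r}(n,\mathcal{C}_{\le\ell})=O\big(n^{1+1/\lfloor \ell/2\rfloor}\big).
\end{align*}
Verstra\"ete~\cite{V} conjectured that this exponent is correct for all $r$ and $\ell$. For $\ell=3$ this is the theorem of Ruzsa and Szemer\'edi~\cite{RS} when $r=3$, and of Erd\H{o}s, Frankl and R\"odl~\cite{EFR} for all $r$. Their lower bounds use Behrend's construction~\cite{B}.

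For $\ell\ge4$ and $r\ge3$, three kinds of constructions are relevant.
\begin{enumerate}
\item \textbf{Random hypergraphs with deletion.} These give $\Omega(n^{1+1/(\ell-1)})$ edges, which is $\Omega(n^{4/3})$ for girth five.

\item \textbf{Algebraic constructions with few paths.} The Berge theta hypergraph $\Theta^{B}_{\ell,t}$ consists of $t$ Berge paths of length $\ell$ with the same two ends, whose inner core vertices and edges are all distinct. Thus $\Theta^{B}_{\ell,2}$ is a Berge cycle of length $2\ell$. Extending work of Conlon~\cite{C}, He and Tait~\cite{HT} found the order of its Tur\'an number when $t$ is very large. Write $\ex_{r}^{lin}$ for the Tur\'an number among linear hypergraphs. Zhang, Xu and Ge~\cite{ZXG} used resultants to prove that $\ex_{3}^{lin}(n,\Theta^{B}_{3,217})=\Theta(n^{4/3})$. These arguments bound the number of paths between two vertices by the degree of a polynomial system, and they do not reach $t=2$.

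\item \textbf{Sets and codes without short linear relations.} Lazebnik and Verstra\"ete~\cite{LV} proved that $\ex_{3}(n,\mathcal{C}_{\le4})=(\frac16+o(1))n^{3/2}$, and they related larger $r$ to a generalization of Sidon sets. It was stated in~\cite{TV} that a method of Ruzsa~\cite{R} gives $n^{3/2-o(1)}$ edges for every $r$. Haymaker, Tait and Timmons~\cite{HTT} pointed out an obstacle to that claim and overcame it for $r\in\{4,5,6\}$. They also showed how to obtain hypergraphs of every uniformity from linear codes. In this way Dumer's codes of distance five and six~\cite{D88,D95} give the exponents $10/7$ for girth five and $4/3$ for girth six.
\end{enumerate}

\textbf{Motivation}: Elimination shows that an algebraic hypergraph has few paths between any two vertices. Can it also describe the remaining cycles well enough to remove all of them, without changing the exponent?

The first case to consider is the following.
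\begin{problem}
Is it true that $\ex_{r}(n,\mathcal{C}_{\le4})=n^{3/2-o(1)}$ for every $r\ge3$?
\end{problem}
We answer this question affirmatively. This also determines the exponent of the linear Tur\'an number of $\Theta^{B}_{2,t}$ for the smallest possible value $t=2$.

\begin{theorem}\label{thm:five}
For every $r\ge3$ there is a constant $C$ such that, for all sufficiently large $n$,
\[
n^{3/2}e^{-C\sqrt{\log n}}\le \ex_{r}(n,\mathcal{C}_{\le4})\le \ex_{r}^{lin}(n,\Theta^{B}_{2,2})=O(n^{3/2}).
\]
\end{theorem}

Next we consider girth six. Here Conlon, Fox, Sudakov and Zhao~\cite{CFSZ} proved the upper bound $o(n^{3/2})$, and $4/3$ is the best exponent we know of that holds for all $r$.

\begin{theorem}\label{thm:six}
For every $r\ge3$ there is a constant $C$ such that, for all sufficiently large $n$,
\[
\ex_{r}(n,\mathcal{C}_{\le5})\ge n^{23/17}e^{-C\sqrt{\log n}}.
\]
\end{theorem}

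Since $\ex_{r}(n,\mathcal{C}_{\le6})=O(n^{4/3})$, it follows that the extremal numbers for girth six and girth seven differ by a power of $n$.

Both theorems come from results on linear equations. Consider the invariant equations
\begin{align}\label{eq:inv}
c_{1}a_{1}+\dots+c_{s}a_{s}=0,\qquad c_{i}\in\Z,\quad |c_{i}|\le k,\quad c_{1}+\dots+c_{s}=0,
\end{align}
where some coefficients may be zero. As in~\cite{R}, a solution is \emph{trivial} if $\sum_{i:\,a_{i}=a}c_{i}=0$ for every $a$. We call a subset of an abelian group \emph{$(s,k)$-free} if it contains only trivial solutions to all the equations~\eqref{eq:inv}. Let $\rho_{s,k}(N)$ be the largest size of an $(s,k)$-free subset of $[N]=\{1,\dots,N\}$. The greedy algorithm and a counting argument give
\[
\Omega(N^{1/(s-1)})\le\rho_{s,k}(N)\le O(N^{1/\lfloor s/2\rfloor}).
\]
The $(4,k)$-free sets are the \emph{$k$-fold Sidon sets} of Lazebnik and Verstra\"ete~\cite{LV}. They conjectured that, for every $k$, there are such sets of size $\Omega(\sqrt N)$ in $\Z_{N}$ for infinitely many $N$.

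\begin{theorem}\label{thm:sets}
For all $s\ge3$ and $k\ge1$ there is a constant $C$ such that, for all sufficiently large $N$,
\[
\rho_{s,k}(N)\ge N^{1/(s-2)}e^{-C\sqrt{\log N}}.
\]
In particular, the largest $k$-fold Sidon set in $[N]$ has size $N^{1/2-o(1)}$.
\end{theorem}

A $k$-fold Sidon set in $[\lfloor N/(5k)\rfloor]$ remains one modulo $N$, so the same size is attained in $\Z_{N}$. For five variables we can go further.

\begin{theorem}\label{thm:sets5}
For every $k\ge1$ there is a constant $C$ such that $\rho_{5,k}(N)\ge N^{6/17}e^{-C\sqrt{\log N}}$ for all sufficiently large $N$.
\end{theorem}

The proofs build on several earlier ideas. Ruzsa~\cite{R} treated certain equations in four variables by placing a Behrend set on a parabola over $\F_{p}$, and this is also the starting point of~\cite{HTT}. Dumer~\cite{D95} and Yekhanin and Dumer~\cite{YD} observed that the lightest words of suitable BCH codes have very restricted supports. They removed these words by adding norm forms, at a polynomial cost in the size. Using number fields to bring positivity into a finite field problem is an idea that also appears in Pohoata's work~\cite{P}. Our contribution is Proposition~\ref{prop:main}, which removes all the exceptional solutions on a moment curve at a subpolynomial cost, including those with irrational or non-real coordinates.

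Table~\ref{table1} compares the bounds. Section~\ref{sec:tech} develops the main technique. Theorems~\ref{thm:five} and~\ref{thm:sets} are proved in Section~\ref{sec:five}, and Theorems~\ref{thm:six} and~\ref{thm:sets5} in Section~\ref{sec:six}. Section~\ref{sec:end} discusses what remains open.

\begin{table}[H]
\centering
\begin{tabular}{|l|c|c|c|}\hline
Hypergraphs & Earlier lower bound & This paper & Upper bound\\\hline
girth five, $r=3$ & $\Omega(n^{3/2})$ \cite{LV} & & $O(n^{3/2})$\\
girth five, $4\le r\le6$ & $n^{3/2-o(1)}$ \cite{HTT} & & $O(n^{3/2})$\\
girth five, all $r$ & $\Omega(n^{10/7})$ \cite{D95,HTT} & $\bm{n^{3/2-o(1)}}$ & $O(n^{3/2})$\\
girth six, all $r$ & $\Omega(n^{4/3})$ \cite{D88,HTT} & $\bm{n^{23/17-o(1)}}$ & $o(n^{3/2})$ \cite{CFSZ}\\\hline
\end{tabular}
\caption{The number of edges in $r$-uniform hypergraphs of girth five and six.}
\label{table1}
\end{table}

\section{Main technique employed}\label{sec:tech}
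We will look for solutions of~\eqref{eq:inv} on the moment curve $(x,x^{2},\dots,x^{s-2})$. The following form of the Vandermonde determinant is used throughout.

\begin{lemma}\label{lem:vand}
Let $z_{1},\dots,z_{t}$ be distinct elements of a field $\F$, and let $b_{1},\dots,b_{t}\in\F$. If $\sum_{i}b_{i}z_{i}^{j}=0$ for $0\le j\le t-1$, then $b_{1}=\dots=b_{t}=0$.
\end{lemma}

The solutions that matter satisfy one equation fewer than Lemma~\ref{lem:vand} needs.

\begin{definition}
Let $s\ge3$, and let $b=(b_{1},\dots,b_{s})$ be a vector of nonzero integers with sum zero. A \emph{$b$-configuration} in a field $\F$ is a tuple $(z_{1},\dots,z_{s})$ of distinct elements of $\F$ such that
\begin{align}\label{eq:conf}
b_{1}z_{1}^{j}+\dots+b_{s}z_{s}^{j}=0\qquad(0\le j\le s-2).
\end{align}
It is \emph{normalized} if $z_{1}=0$ and $z_{2}=1$.
\end{definition}

By the binomial theorem, a map $z\mapsto\alpha z+\beta$ with $\alpha\ne0$ takes $b$-configurations to $b$-configurations. Hence each one can be normalized. The normalized $b$-configurations are the common zeros of
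\[
f_{j}=b_{2}+b_{3}z_{3}^{j}+\dots+b_{s}z_{s}^{j}\qquad(1\le j\le s-2)
\]
at which $\Delta=\prod_{i<l}(z_{l}-z_{i})$ does not vanish. We regard $f_{j}$ and $\Delta$ as polynomials in $z_{3},\dots,z_{s}$.

\begin{example}
For $b=(1,3,-2,-2)$, eliminating $z_{4}$ from $f_{1}=f_{2}=0$ gives $8z_{3}^{2}-12z_{3}+3=0$. The normalized complex configurations are
\[
\Big(0,\ 1,\ \frac{3\pm\sqrt3}{4},\ \frac{3\mp\sqrt3}{4}\Big).
\]
They reduce to configurations in $\F_{p}$ whenever $p>3$ and $3$ is a square modulo $p$. The usual Behrend construction does not apply to them, because their ratios are irrational. For $b=(1,1,1,-3)$ we get $z_{3}^{2}-z_{3}+1=0$ and $z_{4}=(1+z_{3})/3$. These configurations are equilateral triangles together with their centres.
\end{example}

In both cases there are finitely many patterns, and none of them lies on a circle. The next two lemmas show that this always happens. Let $\mathcal{T}_{b}$ be the set of normalized $b$-configurations in $\C$.

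\begin{lemma}\label{lem:finite}
The set $\mathcal{T}_{b}$ is finite, and its elements have algebraic coordinates.
\end{lemma}
\begin{proof}
The Jacobian determinant of $f_{1},\dots,f_{s-2}$ with respect to $z_{3},\dots,z_{s}$ is
\[
(s-2)!\;\prod_{i=3}^{s}b_{i}\prod_{3\le i<l\le s}(z_{l}-z_{i}),
\]
which is nonzero on $\mathcal{T}_{b}$. So each element of $\mathcal{T}_{b}$ is an isolated point of the algebraic set $f_{1}=\dots=f_{s-2}=0$. An algebraic set has finitely many irreducible components, and hence finitely many isolated points. Every field automorphism of $\C$ permutes the finite set $\mathcal{T}_{b}$, so all the coordinates are algebraic.
\end{proof}

\begin{lemma}\label{lem:circle}
The points of a $b$-configuration in $\C$ do not all lie on one circle.
\end{lemma}
\begin{proof}
Suppose that they do. After a map $z\mapsto\alpha z+\beta$ we may assume that $|z_{i}|=1$ for all $i$. Since $s\ge3$, the system~\eqref{eq:conf} contains the equation $\sum_{i}b_{i}z_{i}=0$. The $b_{i}$ are real, so complex conjugation gives $\sum_{i}b_{i}z_{i}^{-1}=0$. Therefore
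\[
\sum_{i=1}^{s}(b_{i}z_{i}^{-1})z_{i}^{j}=0\qquad(0\le j\le s-1).
\]
By Lemma~\ref{lem:vand} all the $b_{i}$ vanish, which is a contradiction.
\end{proof}

Now fix $s\ge3$ and $h\ge1$. Let $\mathcal{W}_{s,h}$ be the finite set of vectors $b\in\Z^{s}$ with sum zero and $0<|b_{i}|\le h$ for all $i$. By Lemma~\ref{lem:finite}, there is a number field $K\subseteq\C$ that contains all coordinates of all $T\in\mathcal{T}_{b}$ with $b\in\mathcal{W}_{s,h}$. Let $\OK$ be its ring of integers. We next show that no new patterns appear modulo a large prime.

\begin{lemma}\label{lem:reduce}
There is a positive integer $\mu$ with the following properties for every $b\in\mathcal{W}_{s,h}$.
\begin{enumerate}
\item[(1)] We have $\mu T_{i}\in\OK$ for all $T\in\mathcal{T}_{b}$ and all $i$.
\item[(2)] Let $p$ be a prime not dividing $\mu$, and let $\pi:\OK\to\F_{p}$ be a ring homomorphism, extended to $\OK[1/\mu]$. Then every normalized $b$-configuration in $\F_{p}$ equals $(\pi(T_{1}),\dots,\pi(T_{s}))$ for some $T\in\mathcal{T}_{b}$.
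\end{enumerate}
\end{lemma}
\begin{proof}
For each $b\in\mathcal{W}_{s,h}$ and each map $\iota:\mathcal{T}_{b}\to\{3,\dots,s\}$, put
\[
g_{\iota}=\Delta\cdot\prod_{T\in\mathcal{T}_{b}}\big(z_{\iota(T)}-T_{\iota(T)}\big)\in K[z_{3},\dots,z_{s}].
\]
A common complex zero of $f_{1},\dots,f_{s-2}$ either is a zero of $\Delta$ or lies in $\mathcal{T}_{b}$. In both cases it is a zero of $g_{\iota}$. By Hilbert's Nullstellensatz, there is an identity
\begin{align}\label{eq:null}
g_{\iota}^{m}=q_{1}f_{1}+\dots+q_{s-2}f_{s-2}
\end{align}
with $m\ge1$ and $q_{j}\in K[z_{3},\dots,z_{s}]$. There are finitely many pairs $(b,\iota)$. Choose $\mu$ so that (1) holds and so that the coefficients of all the $q_{j}$ lie in $\OK[1/\mu]$.

Suppose that a normalized $b$-configuration $y$ in $\F_{p}$ differs from $\pi(T)$ for every $T\in\mathcal{T}_{b}$. For each $T$, choose $\iota(T)$ with $y_{\iota(T)}\ne\pi(T_{\iota(T)})$. Apply $\pi$ to~\eqref{eq:null} and evaluate at $y$. The left side is nonzero and the right side is zero, which is a contradiction.
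\end{proof}

We need one fact from number theory. Landau's prime ideal theorem~\cite{L} states that $\OK$ has $(1+o(1))X/\log X$ prime ideals of norm at most $X$. Only $O(\sqrt X)$ of these have a norm that is not prime. Hence, for every sufficiently large $X$, there are a prime $p\in[X/2,X]$ and a ring homomorphism $\OK\to\F_{p}$.

The following proposition is the main tool of the paper.

\begin{proposition}\label{prop:main}
For all $s\ge3$ and $h\ge1$ there is a constant $C$ with the following property. For every sufficiently large $X$ there are a prime $p\in[X/2,X]$ and a set $B\subseteq\F_{p}$ such that
\[
|B|\ge p\,e^{-C\sqrt{\log p}}
\]
and $B$ contains no $b$-configuration with $b\in\mathcal{W}_{s,h}$.
\end{proposition}
\begin{proof}
Take $K$ and $\mu$ as above. Choose a prime $p\in[X/2,X]$ and a ring homomorphism $\pi:\OK\to\F_{p}$. As $X$ is large, $p$ does not divide $\mu$. All constants below depend only on $s$ and $h$.

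Fix a $\Z$-basis $\omega_{1},\dots,\omega_{D}$ of $\OK$. The \emph{height} of an element of $\OK$ is the largest absolute value of its coordinates in this basis. The height of a vector over $\OK$ is the largest height of an entry. Choose a positive integer $H$ such that multiplication by $\mu$, or by any of the finitely many numbers $\mu T_{i}$, increases heights by a factor of at most $H$. Put
\[
d=\big\lceil\sqrt{\log p}\,\big\rceil,\qquad M=\Big\lfloor\frac{p^{1/(Dd)}}{4H}\Big\rfloor .
\]
Then $M\to\infty$ as $p\to\infty$, and $(4HM)^{Dd}\le p$.

\begin{claim}\label{claim:phi}
There are $u_{1},\dots,u_{d}\in\F_{p}$ such that the map
\[
\varphi:\OK^{d}\to\F_{p},\qquad \varphi(w)=u_{1}\pi(w_{1})+\dots+u_{d}\pi(w_{d}),
\]
does not vanish at any nonzero vector of height less than $2HM$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:phi}]
Let $\alpha\in\OK$ be nonzero and of height less than $2HM$. Its norm is a nonzero integer of absolute value $O((HM)^{D})=O(p^{1/d})$, which is less than $p$. The norm of every element of $\ker\pi$ is divisible by $p$, so $\pi(\alpha)\ne0$.

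Choose $u_{1},\dots,u_{d}$ independently and uniformly at random. By the previous paragraph, each nonzero $w$ of height less than $2HM$ satisfies $\varphi(w)=0$ with probability exactly $1/p$. There are fewer than $(4HM)^{Dd}\le p$ such vectors. Hence some choice avoids all of these events.
\end{proof}

Consider the $M^{Dd}$ vectors
\[
v=\omega_{1}v^{(1)}+\dots+\omega_{D}v^{(D)},\qquad v^{(1)},\dots,v^{(D)}\in\{0,1,\dots,M-1\}^{d}.
\]
Each inner product $v^{(j)}\cdot v^{(l)}$ takes at most $dM^{2}$ values. So there is a set $\Sigma$ of at least $M^{Dd}/(dM^{2})^{D^{2}}$ of these vectors on which all $D^{2}$ inner products are constant. Regard $\Sigma$ as a subset of $\C^{d}$. The squared Hermitian norm
\[
\|v\|^{2}=\sum_{j,l}\omega_{j}\overline{\omega_{l}}\;v^{(j)}\cdot v^{(l)}
\]
is then constant on $\Sigma$.

Let $B=\varphi(\Sigma)$. The difference of two elements of $\Sigma$ has height less than $M$, so $\varphi$ is injective on $\Sigma$ by Claim~\ref{claim:phi}. Since $p^{1/(Dd)}/(8H)\le M\le p^{1/(Dd)}$, we obtain
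\[
|B|\ge p\,(8H)^{-Dd}\,d^{-D^{2}}\,p^{-2D/d}\ge p\,e^{-C\sqrt{\log p}}.
\]

It remains to show that $B$ contains no configuration. Suppose that $x_{i}=\varphi(v_{i})$, with $v_{i}\in\Sigma$ for $1\le i\le s$, form a $b$-configuration for some $b\in\mathcal{W}_{s,h}$. Normalizing it and applying Lemma~\ref{lem:reduce}, we find $T\in\mathcal{T}_{b}$ such that
\[
x_{i}-x_{1}=\pi(T_{i})(x_{2}-x_{1})\qquad(1\le i\le s).
\]
The map $\varphi$ is additive and satisfies $\varphi(\alpha v)=\pi(\alpha)\varphi(v)$ for $\alpha\in\OK$. It therefore vanishes at
\[
\mu(v_{i}-v_{1})-\mu T_{i}(v_{2}-v_{1}).
\]
This vector lies in $\OK^{d}$ and has height less than $2HM$, so it is zero by Claim~\ref{claim:phi}. Thus $v_{i}=v_{1}+T_{i}w$ for all $i$, where $w=v_{2}-v_{1}\ne0$.

Write $v_{1}=v'-\gamma w$, where $\gamma\in\C$ and $v'$ is orthogonal to $w$ in $\C^{d}$. Then
\[
\|v_{i}\|^{2}=\|v'\|^{2}+|T_{i}-\gamma|^{2}\|w\|^{2}.
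\]
The left side does not depend on $i$. Hence the distinct points $T_{1},\dots,T_{s}$ lie on a circle with centre $\gamma$. This contradicts Lemma~\ref{lem:circle}.
\end{proof}

\section{Constructions of hypergraphs of girth five}\label{sec:five}
In this section we construct $(s,k)$-free sets in vector spaces over $\F_{p}$, move them to the integers, and turn them into hypergraphs. We begin with a simple reduction.

\begin{lemma}\label{lem:merge}
Suppose that a subset $S$ of an abelian group is not $(s,k)$-free. Then there are distinct $y_{1},\dots,y_{t}\in S$, with $2\le t\le s$, and nonzero integers $b_{1},\dots,b_{t}$ of absolute value at most $sk$, such that $\sum_{i}b_{i}=0$ and $\sum_{i}b_{i}y_{i}=0$.
\end{lemma}
\begin{proof}
In a nontrivial solution of~\eqref{eq:inv}, collect equal terms and discard those whose total coefficient is zero. At least one term remains. The remaining coefficients sum to zero, so at least two remain.
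\end{proof}

\subsection{Free sets on the moment curve}
\begin{construction}\label{con:moment}
Let $s\ge3$ and $k\ge1$. Take $p$ and $B$ from Proposition~\ref{prop:main} with $h=sk$, where $p>sk$. Define
\[
S=\{(x,x^{2},\dots,x^{s-2}):x\in B\}\subseteq\F_{p}^{s-2}.
\]
\end{construction}

\begin{lemma}\label{lem:moment}
The set $S$ is $(s,k)$-free, and $|S|=|B|$.
\end{lemma}
\begin{proof}
The first coordinate shows that $|S|=|B|$. Suppose that $S$ is not $(s,k)$-free. Lemma~\ref{lem:merge} gives distinct $x_{1},\dots,x_{t}\in B$, with $t\le s$, and integers $0<|b_{i}|\le sk$ with sum zero, such that
\[
\sum_{i=1}^{t}b_{i}x_{i}^{j}=0\qquad(0\le j\le s-2).
\]
The $b_{i}$ are nonzero in $\F_{p}$, so Lemma~\ref{lem:vand} rules out $t\le s-1$. Thus $t=s$, and $(x_{1},\dots,x_{s})$ is a $b$-configuration in $B$ with $b\in\mathcal{W}_{s,sk}$. This contradicts the choice of $B$.
\end{proof}

The usual digit expansion transfers such sets to the integers.

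\begin{lemma}\label{lem:digits}
If $S\subseteq\F_{p}^{m}$ is $(s,k)$-free, then $\rho_{s,k}\big((skp)^{m}\big)\ge|S|$.
\end{lemma}
\begin{proof}
Let $g=skp$. Represent each $y\in S$ by $(y_{0},\dots,y_{m-1})\in\{0,\dots,p-1\}^{m}$, and put $a(y)=1+\sum_{j}y_{j}g^{j}$. This is an injection from $S$ to $[g^{m}]$.

Suppose that $a(y^{(1)}),\dots,a(y^{(s)})$ satisfy~\eqref{eq:inv}. Then $\sum_{j}n_{j}g^{j}=0$, where $n_{j}=\sum_{i}c_{i}y^{(i)}_{j}$ and $|n_{j}|<g$. The first nonzero $n_{j}$ would be divisible by $g$, so all the $n_{j}$ vanish. Hence $\sum_{i}c_{i}y^{(i)}=0$ in $\F_{p}^{m}$. This solution is trivial, and therefore so is the original one.
\end{proof}

\subsection{From free sets to hypergraphs}
The following construction is of the type used in~\cite{RS,EFR,LV}.

\begin{construction}\label{con:hyper}
Let $r\ge3$ and $A\subseteq[N]$. The $r$-partite hypergraph $\mathcal{H}_{r}(A)$ has parts $V_{i}=[(2^{r}+1)N]\times\{i\}$ for $1\le i\le r$, and edges
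\[
e(x,a)=\{(x+2^{i}a,\,i):1\le i\le r\},\qquad x\in[N],\quad a\in A.
\]
\end{construction}

Any two vertices of an edge determine $x$ and $a$. So $\mathcal{H}_{r}(A)$ has $r(2^{r}+1)N$ vertices and $N|A|$ edges.

\begin{lemma}\label{lem:hyper}
Let $\ell\in\{4,5\}$. If $A$ is $(\ell,2^{r})$-free, then $\mathcal{H}_{r}(A)$ has girth greater than $\ell$.
\end{lemma}
\begin{proof}
Suppose that $v_{1},e_{1},\dots,v_{t},e_{t}$ is a Berge cycle with $2\le t\le\ell$. Write $v_{j}\in V_{i_{j}}$ and $e_{j}=e(x_{j},a_{j})$, with indices modulo $t$. We have $i_{j}\ne i_{j+1}$, because an edge has only one vertex in each part. We also have $a_{j}\ne a_{j+1}$, because two edges with the same $a$ and a common vertex are equal.

Put $c_{j}=2^{i_{j+1}}-2^{i_{j}}$. Then $0<|c_{j}|\le2^{r}$ and $\sum_{j}c_{j}=0$. The first coordinate of $v_{j+1}$ minus that of $v_{j}$ is $c_{j}a_{j}$. Summing around the cycle gives
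\[
c_{1}a_{1}+\dots+c_{t}a_{t}=0.
\]
This solution must be trivial. Partition the indices according to the value of $a_{j}$, so that the $c_{j}$ sum to zero on each class. Each class has at least two elements, since no $c_{j}$ is zero. No class contains two cyclically consecutive indices, so each class has at most $\lfloor t/2\rfloor\le2$ elements. It follows that $t=4$ and that the classes are $\{1,3\}$ and $\{2,4\}$.

Now $c_{1}+c_{3}=0$ reads $2^{i_{2}}+2^{i_{4}}=2^{i_{1}}+2^{i_{3}}$. This forces $i_{1}\in\{i_{2},i_{4}\}$, which is a contradiction.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:five} and~\ref{thm:sets}}
Let $N$ be large, and apply Construction~\ref{con:moment} with $X=N^{1/(s-2)}/(sk)$. Then $(skp)^{s-2}\le N$ and $p\ge X/2$. By Lemmas~\ref{lem:moment} and~\ref{lem:digits},
\[
\rho_{s,k}(N)\ge|B|\ge N^{1/(s-2)}e^{-C\sqrt{\log N}}
\]
for a suitable $C=C(s,k)$. A $k$-fold Sidon set is in particular a Sidon set, so $\rho_{4,k}(N)=O(\sqrt N)$. This proves Theorem~\ref{thm:sets}.

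Next let $n$ be large, and put $N=\lfloor n/(r(2^{r}+1))\rfloor$. Take a largest $(4,2^{r})$-free set $A\subseteq[N]$, and add isolated vertices to $\mathcal{H}_{r}(A)$ until it has $n$ vertices. By Lemma~\ref{lem:hyper} and Theorem~\ref{thm:sets},
\[
\ex_{r}(n,\mathcal{C}_{\le4})\ge N\rho_{4,2^{r}}(N)\ge n^{3/2}e^{-C\sqrt{\log n}}
\]
for a suitable $C=C(r)$.

A hypergraph of girth at least five is linear and $\Theta^{B}_{2,2}$-free, which gives the middle inequality of Theorem~\ref{thm:five}. Finally, take any linear $\Theta^{B}_{2,2}$-free hypergraph and choose one pair inside each edge. These pairs are distinct and form a $C_{4}$-free graph, so there are $O(n^{3/2})$ of them. This proves Theorem~\ref{thm:five}.\qed

\begin{remark}
Let $f_{r}(n,v,e)$ be the Brown--Erd\H{o}s--S\'os function, that is, the largest number of edges in an $n$-vertex $r$-uniform hypergraph in which no $e$ edges span at most $v$ vertices. In a hypergraph of girth at least five, any four edges span at least $4r-3$ vertices. On the other hand, a Berge $4$-cycle spans at most $4r-4$ vertices, and an $r$-uniform hypergraph with no Berge $4$-cycle has $O(n^{3/2})$ edges~\cite{GL}. Hence Theorem~\ref{thm:five} gives $f_{r}(n,4r-4,4)=n^{3/2-o(1)}$ for every $r\ge3$.
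\end{remark}

\section{Constructions of hypergraphs of girth six}\label{sec:six}
For $s=5$, Construction~\ref{con:moment} uses three coordinates for each free parameter. In this section we use $17$ coordinates for six parameters. The quadratic coordinates force the points of a solution onto a line. The cubic coordinates then turn them into a configuration on that line. The quadratic coordinates are parity checks of a symmetric rank-metric code (see Schmidt~\cite{S}), and the use of norm forms on blocks of coordinates follows Dumer~\cite{D95}.

Fix a basis of $\F_{p^{6}}$ over $\F_{p}$, so that each $x\in\F_{p^{6}}$ has six coordinates in $\F_{p}$. Fix also an $\F_{p}$-linear isomorphism $x\mapsto(x',x'')$ from $\F_{p^{6}}$ to $\F_{p^{3}}\times\F_{p^{3}}$. Let $\Nm(y)=y^{1+p+p^{2}}$ be the norm from $\F_{p^{3}}$ to $\F_{p}$.

\begin{construction}\label{con:17}
Let $k\ge1$. Take $p$ and $B$ from Proposition~\ref{prop:main} with $s=5$ and $h=5k$, where $p>5k$. Let $Y$ be the set of $x\in\F_{p^{6}}$ whose six coordinates all lie in $B$. Define
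\[
\Psi(x)=\big(x,\ x^{p^{2}+1},\ x^{p^{3}+1},\ \Nm(x'),\ \Nm(x'')\big)\in\F_{p^{6}}\times\F_{p^{6}}\times\F_{p^{3}}\times\F_{p}\times\F_{p},
\]
and let $S=\Psi(Y)$.
\end{construction}

The target of $\Psi$ has dimension $6+6+3+1+1=17$ over $\F_{p}$, and $|S|=|B|^{6}$. We will show that $S$ is $(5,k)$-free.

Suppose that it is not. By Lemma~\ref{lem:merge}, there are distinct $x_{1},\dots,x_{t}\in Y$, with $2\le t\le5$, and integers $0<|b_{i}|\le5k$ such that
\begin{align}\label{eq:rel}
\sum_{i=1}^{t}b_{i}=0,\qquad \sum_{i=1}^{t}b_{i}\Psi(x_{i})=0.
\end{align}
The next two subsections derive a contradiction from~\eqref{eq:rel}.

\subsection{The quadratic coordinates}
The symmetric bilinear form $\langle y,\tilde y\rangle=\sum_{i}b_{i}y_{i}\tilde y_{i}$ on $\F_{p^{6}}^{t}$ is nondegenerate, since each $b_{i}$ is nonzero in $\F_{p}$. Put
\[
\one=(1,\dots,1),\qquad \xi_{j}=\big(x_{1}^{p^{j}},\dots,x_{t}^{p^{j}}\big)\quad(j\in\Z/6\Z),
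\]
and let $U$ be the span of $\one,\xi_{0},\dots,\xi_{5}$.

\begin{lemma}\label{lem:iso}
The form vanishes identically on $U$, and $\dim U\le2$.
\end{lemma}
\begin{proof}
By~\eqref{eq:rel} we have $\langle\one,\one\rangle=0$ and $\langle\one,\xi_{0}\rangle=0$. Taking $p$-th powers gives $\langle\one,\xi_{j}\rangle=0$ for all $j$. So all the $\xi_{j}$ lie in $\one^{\perp}$. This space has dimension $t-1$ and contains $\one$ in its radical. Hence the $6\times6$ matrix $G_{j,l}=\langle\xi_{j},\xi_{l}\rangle$ has rank at most $t-2\le3$.

The matrix $G$ is symmetric and satisfies $G_{j+1,l+1}=G_{j,l}^{p}$. The second and third components of $\Psi$ give $G_{0,2}=G_{0,3}=0$. Therefore
\[
G_{j,l}=0\qquad\text{whenever } l-j\in\{2,3,4\}.
\]
The submatrix with rows $0,1,2,3$ and columns $1,2,3,4$ is thus lower triangular, and its diagonal entries are conjugates of $G_{0,1}$. Since $G$ has rank at most three, we get $G_{0,1}=0$. Now $G$ is a diagonal matrix whose diagonal entries are conjugates of $G_{0,0}$. Its rank is $0$ or $6$, so $G=0$.

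We have shown that $U\subseteq U^{\perp}$. By nondegeneracy, $\dim U\le\lfloor t/2\rfloor\le2$.
\end{proof}

\begin{lemma}\label{lem:line}
There are distinct $z_{1},\dots,z_{t}\in B$ and $\alpha,\delta\in\F_{p^{6}}$, with $\delta\ne0$, such that $x_{i}=\alpha+z_{i}\delta$ for all $i$ and
\[
\sum_{i=1}^{t}b_{i}z_{i}^{j}=0\qquad(0\le j\le2).
\]
\end{lemma}
\begin{proof}
For $1\le l\le6$, let $\eta_{l}\in B^{t}$ list the $l$-th coordinates of $x_{1},\dots,x_{t}$. Every $\F_{p}$-linear map $\F_{p^{6}}\to\F_{p}$ has the form $x\mapsto\sum_{j=0}^{5}(\gamma x)^{p^{j}}$ for some $\gamma\in\F_{p^{6}}$. Hence $\eta_{l}\in U$ for all $l$. The rank of a matrix does not change under field extension. So, by Lemma~\ref{lem:iso}, the vectors $\one,\eta_{1},\dots,\eta_{6}$ span a space of dimension at most two over $\F_{p}$.

As $x_{1}\ne x_{2}$, some $\eta_{l}$ is not a multiple of $\one$. Call it $z=(z_{1},\dots,z_{t})$. Each of $\eta_{1},\dots,\eta_{6}$ is then an $\F_{p}$-linear combination of $\one$ and $z$. This means that $x_{i}=\alpha+z_{i}\delta$ for some $\alpha,\delta\in\F_{p^{6}}$. Since the $x_{i}$ are distinct, $\delta\ne0$ and the $z_{i}$ are distinct. The three required equations are
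\[
\langle\one,\one\rangle=\langle\one,z\rangle=\langle z,z\rangle=0,
\]
which hold by Lemma~\ref{lem:iso}.
\end{proof}

\subsection{The cubic coordinates}
\begin{lemma}\label{lem:17}
The set $S$ of Construction~\ref{con:17} is $(5,k)$-free.
\end{lemma}
\begin{proof}
Assume~\eqref{eq:rel}, and take $z_{i}$, $\alpha$ and $\delta$ from Lemma~\ref{lem:line}. At least one of $\delta'$ and $\delta''$ is nonzero, and by symmetry we may assume that $\delta'\ne0$. Consider the polynomial
\[
P(Z)=\prod_{j=0}^{2}\big((\alpha')^{p^{j}}+Z(\delta')^{p^{j}}\big).
\]
It has degree three, with leading coefficient $\Nm(\delta')\ne0$. Since $z_{i}\in\F_{p}$, we have $P(z_{i})=\Nm(x_{i}')$. So~\eqref{eq:rel} and Lemma~\ref{lem:line} give
\[
0=\sum_{i=1}^{t}b_{i}P(z_{i})=\Nm(\delta')\sum_{i=1}^{t}b_{i}z_{i}^{3}.
\]
Thus $\sum_{i}b_{i}z_{i}^{j}=0$ for $0\le j\le3$. If $t\le4$, this contradicts Lemma~\ref{lem:vand}. If $t=5$, then $(z_{1},\dots,z_{5})$ is a $b$-configuration in $B$ with $b\in\mathcal{W}_{5,5k}$, which contradicts the choice of $B$.
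\end{proof}

\subsection{Proofs of Theorems~\ref{thm:six} and~\ref{thm:sets5}}
Let $N$ be large, and apply Construction~\ref{con:17} with $X=N^{1/17}/(5k)$. By Lemmas~\ref{lem:17} and~\ref{lem:digits},
\[
\rho_{5,k}(N)\ge|B|^{6}\ge N^{6/17}e^{-C\sqrt{\log N}}
\]
for a suitable $C=C(k)$. This proves Theorem~\ref{thm:sets5}.

Now put $N=\lfloor n/(r(2^{r}+1))\rfloor$, and apply Lemma~\ref{lem:hyper} with $\ell=5$ to a largest $(5,2^{r})$-free subset of $[N]$. We obtain
\[
\ex_{r}(n,\mathcal{C}_{\le5})\ge N\rho_{5,2^{r}}(N)\ge n^{23/17}e^{-C\sqrt{\log n}}
\]
for a suitable $C=C(r)$. This proves Theorem~\ref{thm:six}.\qed

\section{Concluding remarks}\label{sectionconclusion}\label{sec:end}
We have determined the exponent for $r$-uniform hypergraphs of girth five and for $k$-fold Sidon sets, for all $r$ and $k$. We have not removed the factor $e^{-C\sqrt{\log n}}$. In particular, we do not decide whether $\ex_{r}(n,\mathcal{C}_{\le4})=\Theta(n^{3/2})$ for $r\ge4$, and we prove the conjecture of Lazebnik and Verstra\"ete only up to a factor $N^{o(1)}$.

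For girth six, a gap remains between the exponents $23/17$ and $3/2$. The proof of Lemma~\ref{lem:circle} works with only $\lfloor s/2\rfloor$ moments in place of $s-2$, and this is exactly the number suggested by the upper bound on $\rho_{s,k}(N)$. What fails with so few moments, for $s\ge5$, is Lemma~\ref{lem:finite}. The patterns then come in families of positive dimension, and their points over $\F_{p}$ need not lift to algebraic numbers of small height. A large set avoiding a whole family of this kind would close the gap.

Longer cycles need a further idea. If $|A|\ge3$, the trivial solutions $(a_{1},a_{2},a_{3},a_{1},a_{2},a_{3})$ can produce Berge $6$-cycles between two parts of $\mathcal{H}_{r}(A)$. It would be interesting to combine Proposition~\ref{prop:main} with a construction on a nonabelian group.

\end{document}
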